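\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\pp}{{\mathcal P}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator*{\argmin}{argmin}

\title{On isotonic regression in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the difficulty of multivariate isotonic regression depends on the number of covariates. A function $f^*:[0,1]^d\to[0,1]$, nondecreasing in each coordinate, is observed at $n$ uniformly random points with Gaussian noise of variance $\sigma^2\ge0$. With $\nu=n/(1+\sigma^2)$, we show that the minimax risk is $\min\{1,d^{-1/2}(\nu^{1/d}-1)^{-1}\}$ up to universal constant factors, for all $d\ge3$ and $\nu\ge2$. Uniformly consistent estimation is therefore possible if and only if $d=o((\log\nu)^2)$. It also follows that monotone Boolean functions can be learned to error $\eps$ from $\exp(O(\sqrt d/\eps))$ uniform examples. This removes the logarithm from the exponent in the 1996 bound of Bshouty and Tamon and matches the known lower bound. Our estimator adapts to the total influence of $f^*$ and to the set of variables on which $f^*$ depends. The main step is to show that bounded functions on $\{-1,1\}^m$ with total influence $K$ have metric entropy $2^{O(K)}\log m$ at constant accuracy. The Fourier entropy--influence conjecture predicts this bound. We prove it unconditionally, by means of a subadditivity inequality for quantization errors on product spaces.
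\end{abstract}

\section{Introduction}

The subject of this paper is the estimation of a bounded regression function of many variables when the only available information is that it increases with each of them. Let $\M_d$ be the class of Borel functions $f:[0,1]^d\to[0,1]$ that are nondecreasing in every coordinate. We call such functions isotonic. We observe $(X_1,y_1),\dots,(X_n,y_n)$ with
\begin{equation}\label{model}
y_i=f^*(X_i)+\xi_i,
\end{equation}
where $f^*\in\M_d$ is unknown, the $X_i$ are uniform on $[0,1]^d$, the $\xi_i$ are $N(0,\sigma^2)$, and all these variables are independent. The noise level $\sigma\ge0$ is known. The risk of an estimator $\tilde f$ is
\[
R(f^*,\tilde f):=\E\|\tilde f-f^*\|^2,
\]
where $\|\cdot\|$ is the $L_2$ norm under the uniform distribution. We write $\nu:=n/(1+\sigma^2)$ for the effective sample size. The letters $C$ and $c$ stand for positive universal constants that may differ between occurrences. In particular, \emph{they never depend on $d$}.

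To set the stage, we recall what is known when $d$ is fixed. For $d=1$ the minimax rate is $n^{-2/3}$; see Zhang \cite{Zhang}. Chatterjee, Guntuboyina and Sen \cite{CGS} treated $d=2$ on a lattice. They proved that the least squares estimator (LSE) attains the minimax rate $n^{-1/2}$ up to logarithmic factors, and that it adapts when $f^*$ depends on only one variable. They asked what happens with more variables and with other designs. Han, Wang, Chatterjee and Samworth \cite{HWCS} showed that for every fixed $d\ge2$ the rate is $n^{-1/d}$ up to logarithmic factors, and Deng and Zhang \cite{DZ} removed these factors for $d\ge3$.

In the model \eqref{model}, these results involve constants that depend on $d$. Moreover, $n^{-1/d}$ is of constant order as soon as $d\ge\log n$. They therefore do not tell us how many covariates a sample of size $n$ can support.

That question has mostly been studied in learning theory, for noiseless $\{0,1\}$-valued functions of $d$ uniform binary covariates. Bshouty and Tamon \cite{BT} showed that $\exp(C\eps^{-1}\sqrt d\log d)$ observations suffice for error $\eps$. Following Blum, Burch and Langford \cite{BBL}, Blais et al.\ \cite{BCOST} showed that $\exp(c\eps^{-1}\sqrt d)$ are necessary when $d^{-1/2}\le\eps\le c$. For continuous covariates, bounds with logarithmic factors in the exponent were obtained by Kunsch \cite{Kunsch}, Harms and Yoshida \cite{HY} and Black \cite{Black}. To our knowledge the gap has remained open in both settings; see \cite{Black} for an account. Because it lies in the exponent, the upper bound for fixed $\eps$ exceeds every fixed power of the lower bound.

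Our main result closes this gap and connects it with the fixed-dimensional theory. Theorems \ref{upper} and \ref{lower} state that, for all $d\ge3$ and $\nu\ge2$,
\begin{equation}\label{main}
c\,\psi_d(\nu)\le\inf_{\tilde f}\sup_{f^*\in\M_d}R(f^*,\tilde f)\le C\psi_d(\nu),
\qquad
\psi_d(\nu):=\min\left\{1,\frac1{\sqrt d\,(\nu^{1/d}-1)}\right\}.
\end{equation}
The rate has three regimes:
\[
\psi_d(\nu)\asymp
\begin{cases}
\nu^{-1/d}/\sqrt d&\text{if } d\le\log\nu,\\
\sqrt d/\log\nu&\text{if }\log\nu\le d\le(\log\nu)^2,\\
1&\text{if } d\ge(\log\nu)^2.
\end{cases}
\]
The new part of \eqref{main} is the upper bound. The lower bound rests on known constructions.

Our second result is an adaptive risk bound. With $U$ uniform on $[0,1]^d$, define the \emph{total influence} of $f\in\M_d$ by
\begin{equation}\label{gamma}
\Gamma(f):=\sum_{i=1}^d\operatorname{Cov}\Big(f(U),\log\frac{U_i}{1-U_i}\Big).
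\end{equation}
Up to a constant factor, this is the sum of the marginal regression slopes on the logit scale. It always lies in $[0,\sqrt d]$. In Theorem \ref{adapt} we prove that the estimator $\hat f$ attaining \eqref{main} satisfies
\begin{equation}\label{adaptintro}
R(f^*,\hat f)\le C\inf_{f\in\M_d}\left\{\|f^*-f\|^2+\frac{\Gamma(f)}{\log\nu}\right\}+\frac{C\log d}{\sqrt\nu}.
\end{equation}
For binary covariates, Biau \cite{Biau} recently showed that the minimax risk over isotonic functions of total influence at most $K$ is between the orders $K^2/(\log n)^{3/2}$ and $K/\sqrt{\log n}$. Inequality \eqref{adaptintro} and Theorem \ref{adaptlower} show that the correct order is $K/\log n$. The same estimator has the property that \cite{CGS} calls variable adaptation: it attains the $r$-dimensional rate, plus a selection cost, when $f^*$ depends on an unknown set of $r$ variables (Theorem \ref{varadap}).

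All our upper bounds come from one metric entropy estimate, Theorem \ref{cube}. It says that a bounded function on $\{-1,1\}^m$ with total influence $K$ can be described, to constant accuracy, by $2^{O(K)}\log m$ bits. The usual route to such a bound is to show that the function has few significant Fourier coefficients. For Boolean functions, Friedgut's argument \cite{Friedgut} gives $2^{O(K^2)}$ coefficients, and Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS} improved this to $2^{O(K\log K)}$. At $K=\sqrt d$ the latter gives no gain over \cite{BT}. The bound $2^{O(K)}$ would follow from the Fourier entropy--influence conjecture of Friedgut and Kalai \cite{FK}, which to our knowledge is open even for monotone functions (see \cite{PS} for recent work).

We work without a fixed basis. For a random function $F$, let $e_s(F)$ be the smallest mean squared error achievable with $2^s$ bits. We prove that, for a function of two groups of variables, $\sum_se_s(F)$ is at most the sum of the corresponding quantities for its rows and its columns, up to a logarithmic error. The leading constant in this inequality is exactly one, a feature inherited from the sharp oracle inequality for convex least squares \cite{Bellec,CGS}. We can therefore halve the set of variables repeatedly, which also halves the total influence, without losing a constant factor at each step.

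Section \ref{results} states the risk bounds. Section \ref{entropy} states the entropy bounds, defines the estimator and derives the upper bounds on its risk. Section \ref{quant}, the core of the paper, proves Theorem \ref{cube}. Section \ref{disc} lists open questions. The Appendix contains the auxiliary proofs and the lower bounds.

\section{Main Results}\label{results}

In this section we assume $d\ge3$ and $\nu\ge2$. All upper bounds concern a single estimator $\hat f$. It is a penalized LSE over a finite subset of $\M_d$, defined in Section \ref{proofs} in terms of $n$, $d$ and $\sigma$ only. We write $[k]:=\{1,\dots,k\}$.

\subsection{Worst case risk bounds}

\begin{theorem}\label{upper}
For every $f^*\in\M_d$, we have $R(f^*,\hat f)\le C\psi_d(\nu)$.
\end{theorem}

No estimator improves on this by more than a universal factor. We say that $f$ is \emph{constant on orthants} if it depends on $x$ only through the indicators $\one\{x_i>1/2\}$, $i\in[d]$.

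\begin{theorem}\label{lower}
For every estimator $\tilde f$ there is a $\{0,1\}$-valued $f^*\in\M_d$ with $R(f^*,\tilde f)\ge c\,\psi_d(\nu)$. If $\nu\le2^d$, then $f^*$ can be taken constant on orthants.
\end{theorem}

\begin{remark}
For $\eps$ below a universal constant, the effective sample size needed for worst case risk $\eps$ thus lies between
\[
\Big(1+\frac c{\eps\sqrt d}\Big)^d\qquad\text{and}\qquad\Big(1+\frac C{\eps\sqrt d}\Big)^d\le e^{C\sqrt d/\eps}.
\]
\end{remark}

\begin{remark}\label{designs}
The upper bound holds for every known product design. Write the covariate as $Q(U)$, where $Q$ is the coordinatewise quantile map and $U$ is uniform. One can draw $U$ from its conditional law given the covariate, estimate $f^*\circ Q\in\M_d$, and average the estimate over the same conditional law. By Jensen's inequality, the last step does not increase the loss.

In particular, for the uniform design on $\{-1,1\}^d$ and $2\le\nu\le2^d$, the minimax risk is of order $\min\{1,\sqrt d/\log\nu\}$. If $f^*$ is $\{0,1\}$-valued, rounding $\hat f$ gives a classifier with expected error at most $4R(f^*,\hat f)$. Taking $\sigma=0$, the sample complexity of learning monotone Boolean functions under the uniform distribution is therefore $\exp(\Theta(\sqrt d/\eps))$ for $d^{-1/2}\le\eps\le c$.
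\end{remark}

\begin{remark}
The ordinary isotonic LSE behaves very differently in high dimensions. Two design points are comparable with probability $2^{1-d}$, and at a point comparable to no other the LSE equals the response. Its mean squared error at the design points is therefore at least $\sigma^2(1-n2^{1-d})$. When $\sigma=1$ and $\log n\asymp d^{2/3}$, for example, it reproduces nearly all of the data, while the minimax risk is of order $d^{-1/6}$.
\end{remark}

\subsection{Adaptive risk bounds}

The factor $\sqrt d$ in the middle regime of \eqref{main} is the order of the largest possible total influence. The next theorem replaces it by the total influence of $f^*$, or of any good approximation to $f^*$.

\begin{theorem}\label{adapt}
Inequality \eqref{adaptintro} holds for every $f^*\in\M_d$.
\end{theorem}

\begin{theorem}\label{adaptlower}
Let $1\le K\le\sqrt d$ and $d\ge16\log_2\nu$. For every estimator $\tilde f$ there is an $f^*\in\M_d$, constant on orthants and with $\Gamma(f^*)\le K$, such that
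\[
R(f^*,\tilde f)\ge c\min\{1,K/\log\nu\}.
\]
\end{theorem}

\begin{remark}
Under the conditions of Theorem \ref{adaptlower}, the two bounds match whenever $\log d\le\nu^{1/3}$. By the argument of Remark \ref{designs}, they also hold for the uniform binary design. For functions constant on orthants, $\Gamma$ is $\log2$ times the total influence used in \cite{Biau}.
\end{remark}

\subsection{Variable adaptation}

\begin{theorem}\label{varadap}
Suppose that $f^*\in\M_d$ depends on at most $r$ coordinates, where $3\le r\le d$. Then
\[
R(f^*,\hat f)\le C\left(\psi_r(\nu)+\frac{r\log(ed/r)}\nu\right).
\]
\end{theorem}

By Theorem \ref{lower}, the first term cannot be avoided even by an oracle who knows the relevant coordinates. The second is the usual cost of selecting $r$ coordinates out of $d$.

\section{General theory of penalized LSEs, Metric Entropy Calculations and the proofs of Theorems \ref{upper}, \ref{adapt} and \ref{varadap}}\label{entropy}

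We first recall an oracle inequality that turns covering numbers into risk bounds. We then state our covering number bounds and combine the two.

\subsection{General theory of penalized LSEs}

Let $\G$ be a finite subset of $\M_d$, and let $\pi(g)>0$ be weights with $\sum_{g\in\G}\pi(g)\le1$. Define
\begin{equation}\label{est}
\hat f\in\argmin_{g\in\G}\left\{\sum_{i=1}^n(y_i-g(X_i))^2+4(1+\sigma^2)\log\frac1{\pi(g)}\right\}.
\end{equation}
The following bound is of a standard type that goes back to Barron \cite{Barron}. A short proof is in Appendix \ref{A1}.

\begin{lemma}\label{oracle}
For every $f^*\in\M_d$,
\[
R(f^*,\hat f)\le\min_{g\in\G}\left\{4\|g-f^*\|^2+\frac{16}\nu\log\frac1{\pi(g)}\right\}.
\]
\end{lemma}

\subsection{Main metric entropy results}

Let $N(\delta,\mathcal F)$ be the smallest number of closed $L_2$ balls of radius $\delta$, centered in $\mathcal F$, that cover $\mathcal F$. A cover with arbitrary centers yields one with centers in $\mathcal F$ if the radius is doubled. Norms and inner products on a finite set always refer to the uniform probability measure.

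For $f:\{-1,1\}^m\to\R$, let $x^{\oplus i}$ be $x$ with its $i$th sign reversed, and put
\[
D_if(x):=\frac{f(x)-f(x^{\oplus i})}2,\qquad I_i(f):=\|D_if\|_1,\qquad I(f):=\sum_{i=1}^mI_i(f).
\]
Let $\II(m,K)$ be the class of all $f:\{-1,1\}^m\to[0,1]$ with $I(f)\le K$. Its members need not be monotone.

\begin{theorem}\label{cube}
For all $m\ge1$, $K\ge0$ and $0<\eps\le1$,
\[
\log N(\sqrt\eps,\II(m,K))\le Ce^{CK/\eps}\log(2m/\eps).
\]
\end{theorem}

Theorem \ref{cube} is proved in Section \ref{quant}. It has the following consequence for isotonic functions.

\begin{theorem}\label{iso}
There is a universal constant $C_1\ge1$ such that, for all $d\ge1$, $K\ge0$ and $0<\eps\le1$,
\begin{equation}\label{coarse}
\log N\big(\sqrt\eps,\{f\in\M_d:\Gamma(f)\le K\}\big)\le C_1e^{C_1K/\eps}\log(2d/\eps).
\end{equation}
Moreover, for all $d\ge3$ and all even integers $q\ge2$,
\begin{equation}\label{fine}
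\log N\Big(\big(C_1/(q\sqrt d)\big)^{1/2},\M_d\Big)\le C_1^d\,q^{d-1}.
\end{equation}
\end{theorem}

For fixed $d$, the exponent of $q$ in \eqref{fine} is due to Gao and Wellner \cite{GW}. What matters here is the dependence on $d$.

The next lemma links the two theorems. For a box $Q\subseteq[0,1]^d$ of volume $|Q|$, let $f_Q\in\M_d$ be the restriction of $f$ to $Q$, rescaled to the unit cube. Let $f^{[p]}$ be obtained by averaging $f$ over the dyadic cubes of side $2^{-p}$. We regard it as a function of $dp$ binary digits, each coded as $\pm1$.

\begin{lemma}\label{infl}
Every $f\in\M_d$ has the following properties.
\begin{enumerate}
\item[(a)] $0\le\Gamma(f)\le\sqrt d$.
\item[(b)] $\|f-f^{[p]}\|^2\le d2^{-p}$ and $I(f^{[p]})\le5\Gamma(f)$ for every $p\ge1$.
\item[(c)] For every even $q\ge2$ there is a partition of $[0,1]$ into $q$ intervals of length at most $3/q$, not depending on $f$, whose $q^d$ product boxes satisfy $\sum_Q|Q|\,\Gamma(f_Q)\le C\sqrt d/q$.
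\end{enumerate}
\end{lemma}

The passage to binary digits in (b) comes from Bourgain et al.\ \cite{BKKKL}, and its connection with entropy-weighted influences from Keller \cite{Keller}. Part (b) and Theorem \ref{cube} give \eqref{coarse}. To obtain \eqref{fine}, we apply \eqref{coarse} inside the boxes of part (c). The details are in Appendices \ref{A2} and \ref{A3}.

\subsection{Proofs of Theorems \ref{upper}, \ref{adapt} and \ref{varadap}}\label{proofs}

We first show that for every $r\ge3$ there is an $\eps>0$ with
\begin{equation}\label{balance}
\eps+\frac1\nu\log N(\sqrt\eps,\M_r)\le C\psi_r(\nu).
\end{equation}
Suppose that $\nu^{1/r}\ge4C_1$. Let $q$ be the largest even integer not exceeding $\nu^{1/r}/(2C_1)$, and let $\eps=C_1/(q\sqrt r)$. Then $q\ge\nu^{1/r}/(4C_1)$, so $\eps\le C\psi_r(\nu)$. By \eqref{fine}, the entropy is at most $\nu2^{-r}/q\le\nu\eps$.

Suppose instead that $\nu^{1/r}<4C_1$. Then $\nu^{1/r}-1\le4C_1(\log\nu)/r$, and so $\psi_r(\nu)\ge c\min\{1,\sqrt r/\log\nu\}$. Take $\eps=\min\{1,4C_1\sqrt r/\log\nu\}$. If $\eps=1$, one ball covers $\M_r$. Otherwise $r/\eps\le(\log\nu)^2$, and \eqref{coarse} with $K=\sqrt r$ bounds the entropy by
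\[
C_1\nu^{1/4}\log\big(2(\log\nu)^2\big)\le\frac{C\nu}{\log\nu}\le C\nu\eps.
\]
This proves \eqref{balance}.

We now define the estimator. It uses two families of covers.
\begin{itemize}
\item For $J\subseteq[d]$ with $|J|=r\ge3$, let $\G_J$ be a minimal cover of the isotonic functions of $x_J$ at the radius given by \eqref{balance}. Spread the mass $2^{-r}/\binom dr$ uniformly over it.
\item For each integer $0\le j\le\log_2\nu$, let $\G'_j$ be a minimal $2^{-j/2}$-cover of $\{f\in\M_d:\Gamma(f)\le2^{-j}(\log\nu)/(4C_1)\}$. Spread the mass $2^{-j-2}$ uniformly over it. By \eqref{coarse}, $\log|\G'_j|\le C_1\nu^{1/4}\log(2d\nu)$.
\end{itemize}
The total mass is less than one. Let $\G$ be the union of these covers, let $\pi(g)$ be the mass received by $g$, and define $\hat f$ by \eqref{est}. Its risk never exceeds one.

\begin{proof}[Proof of Theorem \ref{varadap}]
Let $J$ be a set of $r$ coordinates containing those on which $f^*$ depends. Apply Lemma \ref{oracle} to the element of $\G_J$ nearest to $f^*$, and use \eqref{balance} and $\binom dr\le(ed/r)^r$.
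\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
We may assume $\psi_d(\nu)<1$. Then $\nu\ge(1+d^{-1/2})^d\ge2^{\sqrt d}$, and hence $\nu\psi_d(\nu)\ge\nu^{2/3}/\sqrt d\ge cd$. Theorem \ref{varadap} with $r=d$ now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adapt}]
Fix $f\in\M_d$ and let $\gamma=\max\{1/\nu,\,4C_1\Gamma(f)/\log\nu\}$. If $\gamma>1$, the required bound is trivial. Otherwise choose $j$ with $\gamma\le2^{-j}<2\gamma$. Some $g\in\G'_j$ satisfies $\|f-g\|^2\le2\gamma$, so Lemma \ref{oracle} gives
\[
R(f^*,\hat f)\le8\|f^*-f\|^2+16\gamma+C\nu^{-3/4}\log(2d\nu).
\]
The last term and $1/\nu$ are both at most $C(\log d)/\sqrt\nu$.
\end{proof}

\section{Quantization, Restrictions and the Proof of Theorem \ref{cube}}\label{quant}

We will place the uniform distribution on a packing set and show that the resulting random function can be approximated using few bits. The argument is an induction on the total influence, with two ingredients. Section \ref{sub} splits the variables into two groups. Section \ref{red} discards variables of small influence. They are combined in Section \ref{finish}.

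\subsection{Quantization errors on product spaces}\label{sub}

A \emph{random function} on a finite set $\mathcal X$ is a random element $F$ of $\R^{\mathcal X}$ defined on a finite probability space. For integers $s\ge0$ and $1\le L\le\infty$, define
\[
e_s(F):=\min_{\CC\subset\R^{\mathcal X}:\,|\CC|\le2^{2^s}}\E\min_{g\in\CC}\|F-g\|^2,
\qquad
\Lambda_L(F):=\sum_{0\le s<L}e_s(F).
\]
We call $\CC$ a codebook and its elements codewords. Ties between nearest codewords are broken by a fixed rule. We use the following elementary facts without comment.
\begin{itemize}
\item The sequence $e_s(F)$ is nonincreasing.
\item If $G$ takes at most $2^{2^s}$ values, then $e_s(F)\le\E\|F-G\|^2$.
\item If $|F|\le a$, then the codewords can be taken bounded by $a$.
\item Adding variables on which $F$ does not depend leaves $e_s(F)$ unchanged, because codewords can be averaged over those variables.
\end{itemize}

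Now let $\mathcal X=\mathcal Y\times\mathcal Z$, and let $Y$ and $Z$ be uniform on $\mathcal Y$ and $\mathcal Z$, independently of $F$. The \emph{sections} of $F$ are the random functions $F^{(1)}:=F(\cdot,Z)$ on $\mathcal Y$ and $F^{(2)}:=F(Y,\cdot)$ on $\mathcal Z$.

\begin{theorem}\label{subadd}
If $|F|\le1$ and $2\le L<\infty$, then
\[
\Lambda_L(F)\le\Lambda_L(F^{(1)})+\Lambda_L(F^{(2)})+C\log L.
\]
\end{theorem}

For the rest of this subsection, put
\[
\eta:=L^{-2},\qquad\kappa:=\lceil10+2\log_2(1/\eta)\rceil.
\]
We start with an inequality at a single scale. If each section of the second kind is described by $2^t$ bits, it can be recovered by least squares from about $2^t$ of its entries. It is then enough to describe about $2^t$ sections of the first kind.

\begin{lemma}\label{single}
If $|F|\le2$, then for all $s,t\ge0$,
\[
e_{s+t+\kappa}(F)\le e_s(F^{(1)})+e_t(F^{(2)})+\eta.
\]
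\end{lemma}

\begin{proof}
Let $\CC_1$ and $\CC_2$ be optimal codebooks for $e_s(F^{(1)})$ and $e_t(F^{(2)})$, with codewords bounded by $2$. Let $A(\cdot,z)$ be the element of $\CC_1$ nearest to $F(\cdot,z)$, so that $\E\|F-A\|^2=e_s(F^{(1)})$. Put $k=2^{t+\kappa}$. For $z_1,\dots,z_k\in\mathcal Z$, let
\[
\delta(y):=\max_{g\in\CC_2}\Big|\frac1k\sum_{l=1}^kA(y,z_l)g(z_l)-\langle A(y,\cdot),g\rangle\Big|.
\]
The summands lie in $[-4,4]$. If the $z_l$ are drawn independently and uniformly, then for fixed $A$ and $y$ Hoeffding's lemma bounds the mean of $\delta(y)$ by $(32\log(2|\CC_2|)/k)^{1/2}\le\eta/4$. We can therefore fix nonrandom $z_1,\dots,z_k$ for which $\E\delta(Y)\le\eta/4$.

For each $y$, let $G(y,\cdot)$ be the unique minimizer of
\[
g\mapsto\|g\|^2-\frac2k\sum_{l=1}^kA(y,z_l)g(z_l)
\]
over the convex hull of $\CC_2$. The function $G$ is determined by the codewords $A(\cdot,z_1),\dots,A(\cdot,z_k)$. It thus takes at most $|\CC_1|^k\le2^{2^{s+t+\kappa}}$ values.

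Fix $y$ and write $u=F(y,\cdot)$, $a=A(y,\cdot)$ and $g=G(y,\cdot)$. Let $v$ be the element of $\CC_2$ nearest to $u$. The first order condition for $g$ gives
\[
\langle g,v-g\rangle\ge\frac1k\sum_{l=1}^ka(z_l)(v-g)(z_l)\ge\langle a,v-g\rangle-2\delta(y).
\]
Consequently,
\begin{align*}
\|u-g\|^2&=\|u-a\|^2+\|u-v\|^2+2\langle a-g,v-g\rangle-\|u+g-a-v\|^2\\
&\le\|u-a\|^2+\|u-v\|^2+4\delta(y).
\end{align*}
Averaging over $y$ and taking expectations proves the lemma.
\end{proof}

The last display is a perturbed form of the projection argument behind \cite[Lemma 4.1]{CGS} and \cite{Bellec}. Summing Lemma \ref{single} over $s=t$ would give Theorem \ref{subadd} with an extra factor of $2$, which we cannot afford. We instead split $F$ into orthogonal pieces, each of which has a single scale of complexity, and apply the lemma to each piece. The splitting is an energy increment argument, as in the weak regularity lemma of Frieze and Kannan \cite{FrK}.

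\begin{proof}[Proof of Theorem \ref{subadd}]
\emph{Step 1: the decomposition.} We construct successively finer partitions $\pp_0,\dots,\pp_{L-1}$ of the probability space with $|\pp_s|\le2^{2^s}$. Writing $F_s:=\E[F\mid\pp_s]$, we require for $s\ge\kappa$ that
\begin{equation}\label{reg}
\E\big\|\E[F-F_s\mid W]\big\|^2\le\eta\qquad\text{for every $W$ taking at most $2^{2^{s-\kappa}}$ values.}
\end{equation}
For $s<\kappa$, let $\pp_s$ be trivial. For $s\ge\kappa$, start from $\pp_{s-1}$. As long as some $W$ violates \eqref{reg} for the current partition $\pp$, refine $\pp$ by $W$. Each refinement increases $\E\|\E[F\mid\pp]\|^2\in[0,1]$ by more than $\eta$, so there are at most $1/\eta$ of them. The final partition satisfies $\log_2|\pp_s|\le2^{s-1}+2^{s-\kappa}/\eta\le2^s$.

Let $\pp_L$ be the partition into points, so that $F_L=F$. For $j\in[L]$, put $\Delta_j:=F_j-F_{j-1}$ and $v_j:=\E\|\Delta_j\|^2$. Then $|\Delta_j|\le2$ and $\sum_jv_j\le1$. Since $e_s(F)\le\E\|F-F_s\|^2=\sum_{j>s}v_j$ for $s<L$,
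\begin{equation}\label{s1}
\Lambda_L(F)\le\sum_{j=1}^Ljv_j.
\end{equation}
We also claim that
\begin{equation}\label{s2}
e_{j-1-\kappa}(\Delta_j)\ge v_j-\eta\qquad\text{for }\kappa<j\le L.
\end{equation}
Let $W$ be the codeword nearest to $\Delta_j$ in an optimal codebook. It is $\pp_j$-measurable, so $\E[\Delta_j\mid W]=\E[F-F_{j-1}\mid W]$. By \eqref{reg},
\[
\E\|\Delta_j-W\|^2\ge v_j-\E\big\|\E[\Delta_j\mid W]\big\|^2\ge v_j-\eta,
\]
which is \eqref{s2}.

\emph{Step 2: sections of the pieces.} We show that
\begin{equation}\label{s3}
\sum_{j=1}^Le_{s+\kappa}(\Delta_j^{(i)})\le e_s(F^{(i)})+L\eta\qquad\text{for }s\ge0,\ i=1,2.
\end{equation}
By symmetry we may take $i=1$. Let $\CC_1$ be optimal for $e_s(F^{(1)})$, with codewords bounded by $1$. Let $A(\cdot,z)$ be the codeword nearest to $F(\cdot,z)$, and let $A_j:=\E[A\mid\pp_j]$. Every realization of $(A_j-A_{j-1})(\cdot,z)$ is the mean of a probability distribution on $\CC_1-\CC_1$.

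Following Maurey's method \cite{Pisier}, replace this mean by the average of $k=2^{\kappa-1}$ independent draws from that distribution. The average is unbiased and has mean squared deviation at most $4/k\le\eta$. It lies in a fixed set of at most $|\CC_1|^{2k}\le2^{2^{s+\kappa}}$ functions. Hence
\[
e_{s+\kappa}(\Delta_j^{(1)})\le\E\|\Delta_j-(A_j-A_{j-1})\|^2+\eta.
\]
The functions inside the norm are martingale differences of $F-A$. Their mean squared norms therefore sum to at most $\E\|F-A\|^2=e_s(F^{(1)})$. This proves \eqref{s3}.

\emph{Step 3: summation.} Suppose that $s,t\ge0$ and $s+t=j-1-4\kappa$. Apply Lemma \ref{single} to $\Delta_j$ with indices $s+\kappa$ and $t+\kappa$, and use \eqref{s2}. This gives
\[
v_j\le e_{s+\kappa}(\Delta_j^{(1)})+e_{t+\kappa}(\Delta_j^{(2)})+2\eta.
\]
There are $\max\{j-4\kappa,0\}$ such pairs $(s,t)$. Summing over them, we obtain for every $j\in[L]$
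\[
(j-4\kappa)v_j\le\sum_{0\le s<L}\Big(e_{s+\kappa}(\Delta_j^{(1)})+e_{s+\kappa}(\Delta_j^{(2)})\Big)+2L\eta.
\]
Now sum over $j$ and use \eqref{s1} and \eqref{s3}:
\[
\Lambda_L(F)\le\Lambda_L(F^{(1)})+\Lambda_L(F^{(2)})+4\kappa+4L^2\eta.
\]
The last two terms total at most $C\log L$.
\end{proof}

\subsection{Reducing the number of variables}\label{red}

We need some Fourier analysis on $\{-1,1\}^m$; see \cite{OD}. Write $f=\sum_{S\subseteq[m]}\widehat f(S)\chi_S$ with $\chi_S(x)=\prod_{i\in S}x_i$. Then $D_if=\sum_{S\ni i}\widehat f(S)\chi_S$. The hypercontractive inequality \cite[Chapter 9]{OD} states that every real function $g$ on $\{-1,1\}^m$ satisfies
\begin{equation}\label{hyper}
\sum_S3^{-|S|}\widehat g(S)^2\le\|g\|_{4/3}^2.
\end{equation}

For integers $b\ge2$ and $m\ge1$, let $\BB(b,m)$ be the class of random functions $F$ on $\{-1,1\}^m$ such that
\[
|F|\le1,\qquad\E I(F)\le b,\qquad\E\sum_S(1+1/b)^{|S|}\widehat F(S)^2\le1.
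\]
The last condition implies
\begin{equation}\label{degtail}
\E\sum_{|S|>k}\widehat F(S)^2\le2^{-k/b}\qquad\text{for every }k\ge1.
\end{equation}

Friedgut's argument \cite{Friedgut} shows that such an $F$ essentially depends on at most $2^{O(b\log b)}$ variables. Naming all of them would cost too many bits. We avoid this by hiding each of them at a random position among several dummy variables. A code with $2^s$ bits can then locate only about $2^s$ of them, up to a power of $b$, and only those have to be named.

\begin{lemma}\label{reduce}
There is a universal integer $b_0\ge4$ with the following property. If $b\ge b_0$ and $F\in\BB(b,m)$, then there is $G\in\BB(b,2^{b^2})$ such that
\[
e_{s+\lambda}(F)\le e_s(G)+3b^{-4}\qquad\text{for all }s\ge0,
\]
where $\lambda:=\lceil\log_2\log_2(2m)+10\log_2b\rceil$.
\end{lemma}

\begin{proof}
Put $\eta=b^{-4}$, $k=\lceil6b\log_2b\rceil$, $r=\min\{m,2^{7k}\}$ and $M=8b^4$.

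\emph{Step 1: discarding variables.} Let $\iota(1),\dots,\iota(r)$ be the $r$ coordinates with the largest values of $I_i(F)$, and let $J$ be the set of these (random) coordinates. For $S\subseteq[r]$, put $a_S:=\widehat F(\iota(S))$. Then $\bar F:=\sum_{S\subseteq[r]}a_S\chi_{\iota(S)}$ is the average of $F$ over the coordinates outside $J$. We claim that
\begin{equation}\label{junta}
\E\|F-\bar F\|^2\le\eta.
\end{equation}
This is clear if $r=m$, so suppose $r=2^{7k}$. Since $|D_iF|\le1$, we have $\|D_iF\|_{4/3}^2\le I_i(F)^{3/2}$. Also $I_i(F)\le I(F)/r$ for $i\notin J$. Thus \eqref{hyper} gives
\[
\sum_{S\not\subseteq J,\ |S|\le k}\widehat F(S)^2\le3^k\sum_{i\notin J}I_i(F)^{3/2}\le3^kr^{-1/2}I(F)^{3/2}.
\]
The left side is at most $1$. It is therefore also at most the $2/3$ power of the right side, which is at most $2^{-k}I(F)$. Together with \eqref{degtail}, this yields $\E\|F-\bar F\|^2\le b2^{-k}+2^{-k/b}\le(b+1)b^{-6}\le\eta$.

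\emph{Step 2: hiding the remaining variables.} Let $U_1,\dots,U_r$ be independent, uniform on $[M]$, and independent of $F$. Define a random function of the variables $(x_{i,u})_{i\in[r],u\in[M]}$ by
\[
G(x):=\sum_{S\subseteq[r]}a_S\prod_{i\in S}x_{i,U_i}.
\]
This is $\bar F$ with its variables renamed. Averaging over coordinates preserves the three conditions that define $\BB$, and $rM\le2^{b^2}$ when $b_0$ is large. After adding dummy variables, we thus have $G\in\BB(b,2^{b^2})$.

Fix $s\ge0$. Let $W$ be the codeword nearest to $G$ in an optimal codebook for $e_s(G)$. The function $g_w:=\E[G\mid W=w]$ satisfies $\E\|G-g_W\|^2\le e_s(G)$. Its Fourier expansion is
\[
g_w(x)=\sum_{S\subseteq[r]}\ \sum_{u\in[M]^S}c_w(S,u)\prod_{i\in S}x_{i,u_i},
\qquad
c_w(S,u):=\E[a_S\one\{U_S=u\}\mid W=w].
\]
Define the set of variables located by $w$ as
\[
T_w:=\Big\{i\in[r]:\max_{u\in[M]}\P(U_i=u\mid W=w)\ge\eta\Big\}.
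\]
If $S\not\subseteq T_w$, then $\P(U_S=u\mid W=w)<\eta$ for every $u$. By Cauchy--Schwarz,
\[
c_w(S,u)^2\le\eta\,\E[a_S^2\one\{U_S=u\}\mid W=w].
\]
These terms sum to at most $\eta$. Let $g'_w$ be $g_w$ with these terms removed. Since $G-g_W$ is orthogonal to every function of $W$, we get $\E\|G-g'_W\|^2\le e_s(G)+\eta$.

Now return to the original variables by setting
\[
F^\circ:=\sum_{S\subseteq T_W}c_W(S,U_S)\chi_{\iota(S)}.
\]
Parseval's identity gives $\|\bar F-F^\circ\|\le\|G-g'_W\|$. Moreover, $F-\bar F$ is orthogonal to $\bar F-F^\circ$. Hence, by \eqref{junta},
\begin{equation}\label{circ}
\E\|F-F^\circ\|^2\le e_s(G)+2\eta.
\end{equation}

\emph{Step 3: counting.} The conditional law of $(U_1,\dots,U_r)$ given $W=w$ has density at most $1/\P(W=w)$ with respect to the uniform law. Its Kullback--Leibler divergence from that law is thus at most $\log(1/\P(W=w))$. Because the uniform law is a product, this divergence is at least the sum of the marginal divergences. If $i\in T_w$, some value of $U_i$ has conditional probability $p\ge\eta$. The $i$th marginal divergence is then at least
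\[
p\log(pM)+(1-p)\log(1-p)\ge p(\log8-1)\ge\eta.
\]
It follows that $|T_w|\le\eta^{-1}\log(1/\P(W=w))$.

The values $w$ with $\P(W=w)<\eta2^{-2^s}$ have total probability at most $\eta$. When one of them occurs, replace $F^\circ$ by $0$. This adds at most $\eta$ to \eqref{circ}. For every other $w$ we have $|T_w|\le2^{s+1}b^8$. Since $F^\circ$ is determined by $W$ and $(\iota(i),U_i)_{i\in T_W}$, the modified function takes at most
\[
1+2^{2^s}(mM)^{2^{s+1}b^8}
\]
values. When $b_0$ is large, the binary logarithm of this number is at most $2^sb^{10}\log_2(2m)\le2^{s+\lambda}$.
\end{proof}

\subsection{Proof of Theorem \ref{cube}}\label{finish}

We now alternate Theorem \ref{subadd} and Lemma \ref{reduce}. The variables are split at random, a device that Bourgain and Kalai \cite{BK} and Kelman et al.\ \cite{KKLMS} used to lower Fourier degrees. Let
\[
\Phi(b):=\sup\big\{\Lambda_\infty(F):F\in\BB(b,2^{b^2})\big\}.
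\]

\begin{lemma}\label{linear}
For $b\in\{b_0,2b_0,4b_0,\dots\}$, we have $\Phi(b)\le Cb$.
\end{lemma}

\begin{proof}
We first bound the tail of the sum. Let $F\in\BB(b,2^{b^2})$ and $k\ge1$. The polynomials of degree at most $k$ form a space of dimension $D\le2^{2b^2k}$. Its unit ball has a $2^{-k}$-net with at most $(3\cdot2^k)^D\le2^{2^{4b^2k}}$ points. By \eqref{degtail}, $e_{4b^2k}(F)\le2^{-k/b}+4^{-k}$. Therefore
\begin{equation}\label{tail}
\sum_{s\ge4b^4}e_s(F)\le8b^2\sum_{k\ge b^2}2^{-k/b}\le16b^32^{-b}\le C.
\end{equation}
In particular, $\Phi(b_0)\le4b_0^4+C$.

Now let $b\ge b_0$, $m=2^{4b^2}$ and $F\in\BB(2b,m)$. Choose a subset $V\subseteq[m]$ and a point $z\in\{-1,1\}^m$ uniformly, independently of each other and of $F$. Put $F'(x):=F(x_V,z_{V^c})$. Then $|F'|\le1$ and $\E I(F')=\frac12\E I(F)\le b$. Parseval's identity in $z$ gives
\[
\E\sum_S(1+1/b)^{|S|}\widehat{F'}(S)^2
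=\E\sum_S(1+1/b)^{|S\cap V|}\widehat F(S)^2
=\E\sum_S\Big(1+\frac1{2b}\Big)^{|S|}\widehat F(S)^2\le1.
\]
Thus $F'\in\BB(b,m)$.

Let $L=4(2b)^4$. For each fixed $V$, apply Theorem \ref{subadd} with $\mathcal Y=\{-1,1\}^V$ and $\mathcal Z=\{-1,1\}^{V^c}$. Given $V$, the function $F'$ is the section $F^{(1)}$ with dummy variables added. A codebook for $F'$ can be used for every $V$, so the average of $e_s(F^{(1)})$ over $V$ is at most $e_s(F')$. The same holds for $F^{(2)}$, because $V^c$ has the same law as $V$. Using also \eqref{tail}, we obtain
\[
\Lambda_\infty(F)\le2\Lambda_L(F')+C\log b.
\]
Apply Lemma \ref{reduce} to $F'$. Here $\lambda\le C\log b$, so
\[
\Lambda_L(F')\le\lambda+\Phi(b)+3Lb^{-4}\le\Phi(b)+C\log b.
\]
We have shown that
\[
\frac{\Phi(2b)}{2b}\le\frac{\Phi(b)}b+\frac{C\log b}b.
\]
The error terms are summable along $b=2^jb_0$, which proves the lemma.
\end{proof}

It remains to turn a packing set into an element of $\BB(b,m)$. We first amplify the separation to a constant, by a real-valued version of the familiar device of taking the parity of independent copies. We then smooth.

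\begin{proof}[Proof of Theorem \ref{cube}]
Let $\mathcal S_0$ be a maximal subset of $\II(m,K)$ with pairwise distances greater than $\sqrt\eps$. It is a $\sqrt\eps$-cover. By the pigeonhole principle, it has a subset $\mathcal S$ with $|\mathcal S|\ge|\mathcal S_0|/\lceil2/\sqrt\eps\rceil$ whose members have means within $\sqrt\eps/2$ of each other.

For distinct $f,g\in\mathcal S$, the function $u=f-g$ satisfies $|u|\le1$ and $\operatorname{Var}(u)\ge3\eps/4$. Let $X,X'$ be independent and uniform on $\{-1,1\}^m$. Since $\cos t\le1-t^2/3$ for $|t|\le2$,
\begin{equation}\label{char}
\big|\E e^{\mathrm iu(X)}\big|^2=\E\cos\big(u(X)-u(X')\big)\le1-\tfrac23\operatorname{Var}(u)\le1-\eps/2.
\end{equation}
Put $k=\lceil4/\eps\rceil$. For $f\in\mathcal S$, define a function of $km+1$ signs by
\[
f^\sharp(x_0,x^1,\dots,x^k):=\cos\Big(\frac\pi4x_0+\sum_{l=1}^kf(x^l)\Big).
\]
The cosine is $1$-Lipschitz, so $I(f^\sharp)\le kK+1$. Averaging first over $x_0$ and then using \eqref{char}, we find
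\[
\|f^\sharp-g^\sharp\|^2=1-\operatorname{Re}\big(\E e^{\mathrm iu(X)}\big)^k\ge1-e^{-1}.
\]

Let $b$ be the smallest number of the form $2^jb_0$, $j\ge0$, that is at least $50(kK+1)$. Then $b\le C(1+K/\eps)$. Let $\rho=(1+1/b)^{-1/2}$ and
\[
f^\flat:=\sum_S\rho^{|S|}\widehat{f^\sharp}(S)\chi_S.
\]
This is an average of copies of $f^\sharp$ with some input signs reversed. Hence $|f^\flat|\le1$ and $I(f^\flat)\le b$. Moreover, $\sum_S(1+1/b)^{|S|}\widehat{f^\flat}(S)^2=\|f^\sharp\|^2\le1$, and
\[
\|f^\sharp-f^\flat\|^2\le(1-\rho)\sum_S|S|\widehat{f^\sharp}(S)^2=(1-\rho)\sum_i\|D_if^\sharp\|^2\le\frac{I(f^\sharp)}{2b}\le\frac1{100}.
\]
It follows that $\|f^\flat-g^\flat\|>1/2$ for distinct $f,g\in\mathcal S$.

Let $F=f^\flat$ with $f$ uniform on $\mathcal S$. Then $F\in\BB(b,km+1)$. Take $G$ and $\lambda$ from Lemma \ref{reduce}, and let $s=\lceil64\Phi(b)\rceil$. By Lemma \ref{linear}, $s\le Cb$. Since $e_s(G)\le\Phi(b)/(s+1)$,
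\[
e_{s+\lambda}(F)\le\frac1{64}+3b^{-4}\le\frac1{32}.
\]
By Markov's inequality, at least half of the functions $f^\flat$ lie within distance $1/4$ of an optimal codebook. No codeword is that close to two of them. Therefore
\[
\log_2|\mathcal S|\le1+2^{s+\lambda}\le2^{Cb}\log_2(2km+2)\le Ce^{CK/\eps}\log(2m/\eps).
\]
Adding $\log_2\lceil2/\sqrt\eps\rceil$ gives a bound of the same form for $\log_2|\mathcal S_0|$.
\end{proof}

\section{Discussion}\label{disc}

We have found the minimax risk of isotonic regression under the uniform design, up to universal constants, jointly in the sample size and the dimension $d\ge3$. One estimator attains it and also adapts to the total influence and to the set of relevant variables. Three questions are left open.

First, our results concern sample size and not running time. The estimator \eqref{est} is an exhaustive search. We do not know whether monotone functions can be learned in time $\exp(O(\sqrt d/\eps))$, even when the design points may be chosen.

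Second, we do not prove the Fourier entropy--influence conjecture. Theorem \ref{cube} shows that functions of small total influence have descriptions as short as the conjecture predicts. But our decoder uses the nonlinear projections of Lemma \ref{single}, and the codewords need not have sparse Fourier expansions.

Third, Theorem \ref{subadd} uses the independence of the covariates. Some assumption on the design is necessary, since monotonicity imposes no constraint when the design is supported on an antichain. It would be interesting to know how much dependence is compatible with \eqref{main}.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{oracle}}\label{A1}

Let $\beta=1/(4(1+\sigma^2))$, so that $n\beta=\nu/4$. For $g\in\G$, put $u=g-f^*$ and
\[
Z_g:=\sum_{i=1}^n\big(u(X_i)^2-2\xi_iu(X_i)\big).
\]
Then $\hat f$ minimizes $\beta Z_g+\log(1/\pi(g))$. Integrate first over the noise, and use $2\beta\sigma^2\le1/2$ and $|u|\le1$. This gives
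\[
\E e^{-\beta Z_g}\le\big(\E e^{-\beta u(X_1)^2/2}\big)^n\le\big(1-\beta\|u\|^2/4\big)^n\le e^{-\nu\|u\|^2/16}.
\]
Hence $\E\sum_g\pi(g)\exp(\nu\|g-f^*\|^2/16-\beta Z_g)\le1$. Keep only the term $g=\hat f$ and apply Jensen's inequality. For every $g\in\G$ we obtain
\[
\frac\nu{16}R(f^*,\hat f)\le\E\Big[\beta Z_{\hat f}+\log\frac1{\pi(\hat f)}\Big]\le\frac\nu4\|g-f^*\|^2+\log\frac1{\pi(g)}.
\]
This is the stated bound. \qed

\subsection{Proof of Lemma \ref{infl}}\label{A2}

Let $\mu_i$ be the Stieltjes measure on $(0,1)$ of the nondecreasing function $t\mapsto\E[f(U)\mid U_i=t]$, and let $\mu=\sum_i\mu_i$. Suppose that $\phi$ is absolutely continuous, with $\phi(0)=\phi(1)=0$ and $\phi'\in L_2$. Integration by parts and Cauchy--Schwarz give
\begin{equation}\label{parts}
\int\phi\,d\mu=-\E\Big[\big(f(U)-\tfrac12\big)\sum_{i=1}^d\phi'(U_i)\Big]\le\frac{\sqrt d}2\|\phi'\|.
\end{equation}

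We also record a standard fact. Consider a product grid with $q$ intervals on each axis. Its boxes fall into at most $dq^{d-1}$ diagonal chains, in which the upper corner of each box is the lower corner of the next. Let $\omega_Q$ be the difference between the values of $f$ at the upper and lower corners of $Q$. These differences telescope along each chain, so
\begin{equation}\label{chains}
\sum_Q\omega_Q\le dq^{d-1}.
\end{equation}

(a) Let $h(t)=-t\log t-(1-t)\log(1-t)$. Then $-h'(t)=\log(t/(1-t))$, so $\Gamma(f)=\int h\,d\mu\ge0$. Since $\|h'\|^2=\pi^2/3<4$, the upper bound follows from \eqref{parts}.

(b) By \eqref{chains} with $q=2^p$, we have $\|f-f^{[p]}\|^2\le2^{-dp}\sum_Q\omega_Q\le d2^{-p}$.

Let $r_j(t)=\pm1$ according as the $j$th binary digit of $t$ is $1$ or $0$, and let $\tau_j(t)=-\int_0^tr_j$. The function $f^{[p]}$ is nondecreasing in each digit. The influence of the $j$th digit of the $i$th coordinate is therefore $\E[f(U)r_j(U_i)]=\int\tau_j\,d\mu_i$. With $t'=\min\{t,1-t\}$, we have $0\le\tau_j(t)\le\min\{t',2^{-j}\}$. Hence
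\[
\sum_{j\ge1}\tau_j(t)\le t'\log_2(1/t')+2t'\le3t'\log_2(1/t')\le5h(t).
\]
Integrating against $\mu$ gives $I(f^{[p]})\le5\Gamma(f)$.

(c) Write $q=2l$. Use the points $t_j=\frac12(j/l)^3$, $0\le j\le l$, and their reflections about $1/2$. For $0\le j<l$ we have $t_{j+1}-t_j\le3(j+1)^2/(2l^3)\le3/q$. On each interval $[a,a']$ of the partition, define
\[
\phi(t):=(a'-a)\,h\Big(\frac{t-a}{a'-a}\Big).
\]
By \eqref{gamma} and the identity in \eqref{parts}, $\sum_Q|Q|\,\Gamma(f_Q)=\int\phi\,d\mu$.

On $[0,t_1]$, the bound $h(v)\le Cv^{2/3}$ gives $\phi(t)\le Ct_1^{1/3}t^{2/3}\le Ct^{2/3}/q$. On $[t_j,t_{j+1}]$ with $1\le j<l$, we have $\phi(t)\le6j^2/l^3\le Ct^{2/3}/q$. By symmetry, $\phi\le C\phi_0/q$ on $[0,1]$, where $\phi_0(t)=\min\{t,1-t\}^{2/3}$. Since $\mu\ge0$ and $\phi_0'\in L_2$, applying \eqref{parts} to $\phi_0$ finishes the proof. \qed

\subsection{Proof of Theorem \ref{iso}}\label{A3}

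For \eqref{coarse}, take $p=\lceil\log_2(16d/\eps)\rceil$. By Lemma \ref{infl}(b), every $f\in\M_d$ with $\Gamma(f)\le K$ lies within $\sqrt\eps/4$ of $\II(dp,5K)$. Cover the latter class at radius $\sqrt\eps/4$ using Theorem \ref{cube}. This covers the former class at radius $\sqrt\eps/2$, and doubling the radius gives \eqref{coarse}.

For \eqref{fine}, we use the following case of Gao and Wellner \cite[Theorem 1.1]{GW}, namely dimension three and the $L_2$ metric:
\begin{equation}\label{gw}
\log N(\sqrt\eps,\M_3)\le C\eps^{-2}\qquad\text{for }0<\eps<1.
\end{equation}
Put $\eps=1/(q\sqrt d)$ and $\delta=3^{-d}d^{-2}$, and take the grid of Lemma \ref{infl}(c). Every box has volume at most $(3/q)^d$, and
\begin{equation}\label{delta}
\delta\,(3/q)^d\,dq^{d-1}\le\eps.
\end{equation}

For each $\gamma\in\{1,\frac12,\frac14,\dots\}$ with $\gamma\ge\delta^2$, take a minimal $\sqrt\gamma$-cover of $\{g\in\M_d:\Gamma(g)\le d\gamma\}$. Let $\mathcal N$ be the union of these covers, of which there are at most $Cd$. By \eqref{coarse}, $\log|\mathcal N|\le C^d$. Every $g\in\M_d$ has $\Gamma(g)/d\le1$, and hence satisfies
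\begin{equation}\label{local}
\min_{g'\in\mathcal N}\|g-g'\|^2\le2\big(\delta^2+\Gamma(g)/d\big).
\end{equation}
We describe a given $f\in\M_d$ in three parts. The cost of a part is the logarithm of the number of its possible values.

\begin{enumerate}
\item Record $\lfloor f/\delta\rfloor$ at the $(q+1)^d$ grid points. This array is determined by $1/\delta$ upper sets. Each upper set consists of $(q+1)^{d-2}$ planar staircases, and there are at most $4^{q+1}$ possible staircases. The cost is at most $\delta^{-1}(q+1)^{d-1}\log4\le C^dq^{d-1}$.

\item Call a box \emph{active} if the recorded values at its lower and upper corners differ. Each diagonal chain contains at most $1/\delta$ active boxes, so there are at most $dq^{d-1}/\delta$ in total. For each of them, record the element of $\mathcal N$ nearest to $f_Q$. The cost is at most $C^dq^{d-1}$. By \eqref{local}, \eqref{delta} and Lemma \ref{infl}(c), the squared error on the active boxes is at most
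\[
2\delta^2(3/q)^d\,\frac{dq^{d-1}}\delta+\frac2d\sum_Q|Q|\,\Gamma(f_Q)\le C\eps.
\]

\item Let $\underline f$ be obtained from $f$ by rounding its last $d-3$ arguments down to the grid. On an inactive box, $|f-\underline f|\le\omega_Q<\delta$ almost everywhere. By \eqref{chains} and \eqref{delta}, the integral of $(f-\underline f)^2$ over the inactive boxes is at most $\eps$. The function $\underline f$ consists of $q^{d-3}$ elements of $\M_3$. Record each of them to squared error $\eps$. By \eqref{gw}, the cost is at most $Cq^{d-3}\eps^{-2}=Cdq^{d-1}$. The resulting squared error on the inactive boxes is at most $4\eps$.
\end{enumerate}

The three parts determine a function within squared distance $C\eps$ of $f$, at a total cost of at most $C^dq^{d-1}$. This proves \eqref{fine}. \qed

\subsection{Proofs of Theorems \ref{lower} and \ref{adaptlower}}

We use Assouad's method. Call disjoint sets $A_0,A_1,\dots,A_k\subseteq[0,1]^d$ a \emph{free system} if $|A_u|\le1/\nu$ for all $u\in[k]$ and
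\[
f_\tau:=\one_{A_0}+\sum_{u=1}^k\tau_u\one_{A_u}\in\M_d\qquad\text{for every }\tau\in\{0,1\}^k.
\]
Its \emph{mass} is $\alpha:=\sum_{u=1}^k|A_u|$. We claim that every estimator $\tilde f$ satisfies
\begin{equation}\label{assouad}
\max_\tau R(f_\tau,\tilde f)\ge c\,\alpha.
\end{equation}
Suppose that $\tau$ and $\tau'$ differ only in coordinate $u$. The Hellinger affinity between the corresponding laws of one observation is $1-x$, where
\[
x=|A_u|\big(1-e^{-1/(8\sigma^2)}\big)\le\min\Big\{\frac12,\frac9{8n}\Big\}.
\]
For $\sigma=0$ the exponential is read as $0$. The affinity for $n$ observations is thus at least $e^{-9/4}$, so the total variation distance is at most $1-\frac12e^{-9/2}$. Also $\int_{A_u}\tilde f^2+\int_{A_u}(1-\tilde f)^2\ge|A_u|/2$. The contributions of $A_u$ to the risks at $f_\tau$ and $f_{\tau'}$ therefore sum to at least $c|A_u|$. Averaging over $\tau$ and summing over $u$ gives \eqref{assouad}.

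Let $w=\lceil\log_2\nu\rceil$, so that $w\le2\log_2\nu$. We use two known constructions.

\emph{Random conjunctions} (Talagrand \cite{Tal}; see also \cite{Black}). Let $4w\le r\le d$. We construct a free system that depends only on the set $P(x):=\{i\in[r]:x_i>1/2\}$ and has mass
\begin{equation}\label{dnf}
\alpha\ge c\min\{1,\sqrt r/w\}.
\end{equation}
A uniformly random $w$-subset of $[r]$ lies in a given set of size $l$ with probability $p_l=\prod_{j=0}^{w-1}(l-j)/(r-j)$. Let $l_0=\lceil r/2\rceil$ and $k=\lceil1/p_{l_0}\rceil$, and draw $k$ such subsets $S_1,\dots,S_k$ independently. Let $A_0$ be the set of $x$ for which $S_u\subseteq P(x)$ for at least two indices $u$. For $u\in[k]$, let $A_u$ be the set of $x$ for which $u$ is the only such index. The collection of such indices grows with $x$, and $|A_u|\le2^{-w}\le1/\nu$. So these sets form a free system.

If $l_0\le l\le l_0+r/(16w)$, then $1\le p_l/p_{l_0}\le(1+1/(4w))^w\le e^{1/4}$. Since $p_{l_0}\le3/5$, also $p_l\le4/5$. A point with $|P(x)|=l$ thus belongs to $A_1\cup\dots\cup A_k$ with probability $kp_l(1-p_l)^{k-1}\ge e^{-7}$. Binomial probabilities within $\sqrt r$ of the mean are at least $c/\sqrt r$, so such points have total volume at least $c\min\{1,\sqrt r/w\}$. Hence \eqref{dnf} holds for some choice of $S_1,\dots,S_k$.

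\emph{An antichain of cubes} (compare \cite{HWCS}). Let $q=\lceil\nu^{1/d}\rceil$, and partition $[0,1]^d$ into $q^d$ equal cubes indexed by $[q]^d$. By Chebyshev's inequality, some value of the index sum is shared by a fraction at least $c/(q\sqrt d)$ of the cubes. Take these cubes as $A_1,\dots,A_k$, and let $A_0$ be the union of the cubes with a larger index sum. This is a free system of mass at least $c/(q\sqrt d)$.

\begin{proof}[Proof of Theorem \ref{lower}]
If $d\ge4w$, use \eqref{assouad} and \eqref{dnf} with $r=d$. This suffices, because $\nu^{1/d}-1\ge(\log\nu)/d$ implies $\psi_d(\nu)\le\min\{1,\sqrt d/\log\nu\}$.

If $d<4w$, then $\nu^{1/d}\ge2^{1/8}$, and so $q\le C(\nu^{1/d}-1)$. The antichain of cubes then has mass at least $c\,\psi_d(\nu)$. When $\nu\le2^d$ we have $q=2$, so the functions $f_\tau$ can be taken constant on orthants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{adaptlower}]
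If $K^2\ge4w$, use \eqref{assouad} and \eqref{dnf} with $r=\lfloor K^2\rfloor$. By Lemma \ref{infl}(a), $\Gamma(f_\tau)\le\sqrt r\le K$.

Otherwise take $r=4w$, and let $j$ be the smallest integer $j\ge4$ with $2^{-j}\sqrt r\le K/2$. Then $j\le r$, so $r+j\le8w\le d$. Also $2^{-j}\ge K/(16\sqrt r)$. Intersect every set of the system in \eqref{dnf} with $\{x:x_{r+1},\dots,x_{r+j}>1/2\}$. The result is a free system whose functions satisfy
\[
\Gamma(f_\tau)\le2^{-j}\sqrt r+j2^{1-j}\log2\le K.
\]
Its mass is at least $c2^{-j}/\sqrt w\ge cK/w$, and \eqref{assouad} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Barron} A.~R. Barron. Complexity regularization with application to artificial neural networks. In \emph{Nonparametric Functional Estimation and Related Topics}, 561--576. Kluwer, 1991.

\bibitem{Bellec} P.~C. Bellec. Sharp oracle inequalities for least squares estimators in shape restricted regression. \emph{Ann. Statist.} 46:745--780, 2018.

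\bibitem{Biau} G. Biau. Influence as soft sparsity: Estimation of monotone functions on $\{0,1\}^d$. arXiv:2605.19648, 2026.

\bibitem{Black} H. Black. Nearly optimal bounds for sample-based testing and learning of $k$-monotone functions. In \emph{APPROX/RANDOM}, 2024. arXiv:2310.12375.

\bibitem{BCOST} E. Blais, C.~L. Canonne, I.~C. Oliveira, R.~A. Servedio and L.-Y. Tan. Learning circuits with few negations. In \emph{APPROX/RANDOM}, 2015.

\bibitem{BBL} A. Blum, C. Burch and J. Langford. On learning monotone Boolean functions. In \emph{FOCS}, 1998.

\bibitem{BKKKL} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77:55--64, 1992.

\bibitem{BK} J. Bourgain and G. Kalai. Influences of variables and threshold intervals under group symmetries. \emph{Geom. Funct. Anal.} 7:438--461, 1997.

\bibitem{BT} N.~H. Bshouty and C. Tamon. On the Fourier spectrum of monotone functions. \emph{J. ACM} 43:747--770, 1996.

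\bibitem{CGS} S. Chatterjee, A. Guntuboyina and B. Sen. On matrix estimation under monotonicity constraints. \emph{Bernoulli} 24:1072--1100, 2018.

\bibitem{DZ} H. Deng and C.-H. Zhang. Isotonic regression in multi-dimensional spaces and graphs. \emph{Ann. Statist.} 48:3672--3698, 2020.

\bibitem{Friedgut} E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica} 18:27--35, 1998.

\bibitem{FK} E. Friedgut and G. Kalai. Every monotone graph property has a sharp threshold. \emph{Proc. Amer. Math. Soc.} 124:2993--3002, 1996.

\bibitem{FrK} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19:175--220, 1999.

\bibitem{GW} F. Gao and J.~A. Wellner. Entropy estimate for high-dimensional monotonic functions. \emph{J. Multivariate Anal.} 98:1751--1764, 2007.

\bibitem{HWCS} Q. Han, T. Wang, S. Chatterjee and R.~J. Samworth. Isotonic regression in general dimensions. \emph{Ann. Statist.} 47:2440--2471, 2019.

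\bibitem{HY} N. Harms and Y. Yoshida. Downsampling for testing and learning in product distributions. In \emph{ICALP}, 2022.

\bibitem{Keller} N. Keller. On the influences of variables on Boolean functions in product spaces. \emph{Combin. Probab. Comput.} 20:83--102, 2011.

\bibitem{KKLMS} E. Kelman, G. Kindler, N. Lifshitz, D. Minzer and M. Safra. Towards a proof of the Fourier--entropy conjecture? \emph{Geom. Funct. Anal.} 30:1097--1138, 2020.

\bibitem{Kunsch} R.~J. Kunsch. The difficulty of Monte Carlo approximation of multivariate monotone functions. \emph{J. Approx. Theory} 241:33--56, 2019.

\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{PS} M. Paraashar and N. Saurabh. Fourier entropy bounds via approximations. arXiv:2611.06451, 2026.

\bibitem{Pisier} G. Pisier. Remarques sur un r\'esultat non publi\'e de B. Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1980--1981.

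\bibitem{Tal} M. Talagrand. How much are increasing sets positively correlated? \emph{Combinatorica} 16:243--258, 1996.

\bibitem{Zhang} C.-H. Zhang. Risk bounds in isotonic regression. \emph{Ann. Statist.} 30:528--555, 2002.

\end{thebibliography}
\end{document}
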